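\documentclass[11pt]{amsart}

\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[square]{natbib}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\sN}{\mathsf N}
\newcommand{\sE}{\mathsf E}
\newcommand{\sS}{\mathsf S}
\newcommand{\sW}{\mathsf W}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cost}{cost}
\newcommand{\defn}[1]{\textbf{#1}}

\title{Eulerian walkers on periodic graphs have range exponent $d/(d+1)$ or $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

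\begin{document}

\begin{abstract}
An Eulerian walker, or rotor walk, leaves each vertex along its edges in a
fixed cyclic order. Bou-Rabee and Peres proved that for independent uniform
initial rotors, on the clockwise square lattice and on doubly periodic graphs
of maximum degree three, the range has a limit shape and size of order
$t^{2/3}$. We treat every periodic graph in $\R^d$, with any periodic mechanism
and any periodic product law, and show that only two behaviors occur. If the
first circuit has finite mean duration, then the shape theorem holds with range
exponent $d/(d+1)$, a power-saving error term, and a conical local time.
Otherwise the range has size $t^{1-o(1)}$, and in the plane at least of order
$t/\log t$. We also give a harmonically embedded doubly periodic plane graph on
which the clockwise walk with uniform rotors is transient, disproving a
conjecture of Bou-Rabee and Peres.
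\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In a \defn{rotor walk}, or \defn{Eulerian walker} model, every vertex of a graph
sends the walker to its neighbors in turn. The only randomness is the place in
this cyclic order at which each vertex begins. \citet{PDDK} predicted that on
the square lattice the explored region has radius of order $t^{1/3}$ at time
$t$. Simulations by \citet{KD} indicated a limit shape, and a number of visits
that falls off linearly with the distance from the origin.

\citet[Theorem~1.1]{BP} proved recurrence, a shape theorem, and the law
$ct^{2/3}$ for the number of visited sites. Their theorem covers uniform rotors
on the clockwise square lattice and on doubly periodic graphs of maximum degree
three, and it has no error term. It rests on a sufficient condition that is
believed to fail on other lattices with the same behavior. They asked which
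graphs satisfy its conclusions. We give a necessary and sufficient condition,
valid for all periodic graphs in all dimensions. When it holds we obtain a
quantitative form of their theorem, and when it fails we show that the range is
nearly linear.

\subsection{Main results}

Let $d\geq2$. A \defn{periodic graph} in $\R^d$ is a connected, locally finite,
simple graph $G=(V,E)$ with $V\subset\R^d$, invariant under a rank-$d$ lattice
of translations that has finitely many orbits in $V$. It need not be planar. A
\defn{rotor mechanism} consists of a cyclic permutation $\pi_x$ of the directed
edges out of each vertex $x$. The \defn{initial rotor} $\rho(x)$ is one of these
edges. The walk $X_0,X_1,\ldots$ makes its $k$th departure from $x$ along
$\pi_x^k(\rho(x))$. We always assume that the mechanism is invariant under the
lattice, and that the initial rotors have a \defn{periodic product law}: they
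are independent, and their laws are invariant under the lattice.

Unless stated otherwise, the walk starts at a vertex $o$, which we place at the
origin. Its \defn{range} and \defn{local time} are
\[
R_t\coloneqq\{X_0,\ldots,X_t\},\qquad u_t(x)\coloneqq\#\{0\leq s<t:X_s=x\}\,.
\]
It is \defn{recurrent} if it visits every vertex infinitely often, and
\defn{transient} otherwise. The $n$th \defn{circuit} ends at time
\[
T(n)\coloneqq\inf\{t\geq0:X_t=X_0\text{ and }u_t(X_0)\geq n\deg(X_0)\}\,.
\]
Put $A_n\coloneqq R_{T(n)}$ if $T(n)<\infty$, and $A_n\coloneqq V$ otherwise.
Writing $\E_x$ for expectation when the walk starts at $x$, define the
\defn{mean circuit time}
\[
\chi\coloneqq\max_{x\in V}\E_xT(1)\in(0,\infty]\,.
\]

\begin{theorem}\label{thm:main}
Consider a periodic graph in $\R^d$ with a periodic rotor mechanism and a
periodic product law.
\begin{enumerate}[label=\textup{(\roman*)}]
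\item Suppose that $\chi<\infty$. There are a deterministic compact convex set
$B$, with the origin in its interior, and deterministic constants
$\kappa,c_*,C>0$ with the following property. Set
\[
\mu(x)\coloneqq\inf\{s>0:x\in sB\},\qquad r_t\coloneqq\kappa t^{1/(d+1)},
\qquad \varepsilon_t\coloneqq Ct^{1/(2d+2)}\log t\,.
\]
Almost surely the walk is recurrent and, for all large $n$ and $t$,
\begin{gather}
(n-C\sqrt n\log n)B\cap V\subseteq A_n\subseteq(n+C\sqrt n\log n)B\,,
\label{eq:shape-n}\\
(r_t-\varepsilon_t)B\cap V\subseteq R_t\subseteq(r_t+\varepsilon_t)B\,,
\label{eq:shape-t}\\
\bigl||R_t|-c_*t^{d/(d+1)}\bigr|\leq Ct^{(2d-1)/(2d+2)}\log t\,,
\label{eq:size}\\
\sup_{x\in V}\left|\frac{u_t(x)}{\deg(x)}-(r_t-\mu(x))_+\right|
\leq\varepsilon_t\,.\label{eq:local}
\end{gather}
\item Suppose that $\chi=\infty$. There are deterministic $c,C>0$ such that
almost surely, for all large $t$,
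\begin{equation}\label{eq:gap}
|R_t|\geq t\exp\bigl(-C\sqrt{\log t}\,\log\log t\bigr)\,.
\end{equation}
If $d=2$, then almost surely
\begin{equation}\label{eq:gap-plane}
|R_t|\geq\frac{ct}{\log t}\quad\text{for all large $t$},\qquad\text{and}\qquad
\limsup_{t\to\infty}\frac{|R_t|}t>0\,.
\end{equation}
\end{enumerate}
\end{theorem}

Thus the range exponent $\lim\log|R_t|/\log t$ always exists, and it equals
$d/(d+1)$ or $1$. In the plane, the conclusions of \citet[Theorem~1.1]{BP} hold
if and only if $\chi<\infty$. Some assumption on the rotors is needed for such a
gap, since suitably chosen mechanisms and configurations produce intermediate
growth rates \citep[Section~3]{FLP}.

Finiteness of $\chi$ can be detected at a single scale.

\begin{proposition}\label{prop:criterion}
The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\chi<\infty$.
\item There is an integer $m\geq1$ such that, from every starting vertex, the
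walk visits at least $m$ vertices by time $T(1)$ with probability less than
$1/m$.
\item There are $c,C>0$ such that, from every starting vertex and for every
$r\geq0$, the walk reaches graph distance greater than $r$ by time $T(1)$ with
probability at most $Ce^{-cr}$.
\end{enumerate}
\end{proposition}

Condition~(b) involves finitely many rotors. Hence the periodic product laws
with $\chi<\infty$ form an open set, and whenever the first alternative holds it
can be certified by a finite computation. The path estimates of \citet{BP}
supply the following examples.

\begin{proposition}\label{prop:examples}
For uniform rotors, $\chi<\infty$ on the square lattice with the clockwise
mechanism, and on every periodic graph in $\R^d$ of maximum degree three with
any periodic mechanism.
\end{proposition}

On the square lattice we therefore obtain
\[
|R_t|=c_*t^{2/3}+O(t^{1/2}\log t)\,,
\]
the boundary of the range is located to within $O(t^{1/6}\log t)$, and
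\eqref{eq:local} proves the linear profile observed by \citet{KD}, with $\mu$ in
place of the Euclidean norm.

An embedding is \defn{harmonic} if each vertex is the average of its neighbors.
\citet[Problem~1]{BP} conjectured that their theorem extends to harmonic
embeddings of doubly periodic plane graphs. This is false, even for the
clockwise mechanism.

\begin{proposition}\label{prop:harmonic}
There is a harmonically embedded doubly periodic plane graph on which the
clockwise rotor walk with independent uniform initial rotors is almost surely
transient and satisfies $\liminf|R_t|/t>0$.
\end{proposition}

Theorem~\ref{thm:main} does not say which alternative holds for a given lattice.
In particular, we do not settle the triangular lattice; see
Section~\ref{sec:open}.

\subsection{Proof overview}

Following \citet{BP}, we write $A_n=\Phi^n(\{o\})$ for a random monotone map
$\Phi$ on sets of vertices. The proof has three steps.

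\medskip\noindent\textbf{Step 1.} We show that $\Phi$ is additive:
$\Phi(S)=\bigcup_{x\in S}\Phi(\{x\})$. The reason is that the maximum of two
functions with the conservation property of a local time again has that
property. Moreover, $\Phi(S)$ ignores the rotors in $S$, so $(A_n)$ is a Markov
chain. These two facts replace the correlation inequalities of percolation, and
they yield Proposition~\ref{prop:criterion}.

\medskip\noindent\textbf{Step 2.} When $\chi<\infty$, each circuit advances the
range by at most a logarithmic distance. The expected number of circuits still
needed to reach a given vertex then gives a martingale with small increments, so
passage times are concentrated. Cutting a geodesic with the Borsuk--Ulam theorem
shows that their means are nearly additive.

\medskip\noindent\textbf{Step 3.} When $\chi=\infty$, a single circuit escapes a
bounded multiple of any parallelepiped, whatever its size and shape, with
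probability bounded below. In the plane, boundedly many translates of $A_n$
enclose a parallelogram comparable to its convex hull. It follows that the hull
grows exponentially. In higher dimensions we instead join long jumps by short
connections, and obtain superpolynomial growth. In both cases few circuits are
completed by time $t$, so no vertex is visited often and the range is large.

\subsection{Related work}

\citet{FLP} proved $|R_t|\geq ct^{d/(d+1)}$ for every initial configuration on a
periodic graph, and a quantitative shape theorem on the comb. The circuit map,
its monotonicity, and the associated passage time are due to \citet{BP}. Our
description of that map uses a least action principle of the kind in \citet{FL}.
Live paths, which appear only in Sections~\ref{sec:examples}
and~\ref{sec:harmonic}, come from \citet{AH}. For recent shape theorems for
excited walks, see \citet{Nguyen} and \citet{BNPS}.

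Our tools have counterparts in percolation. Proposition~\ref{prop:criterion} is
modeled on the finite-size criteria of \citet{Hammersley} and \citet{DCT}. The
error terms are analogous to those of \citet{Kesten} and \citet{Alexander} in
first-passage percolation. The martingale of expected remaining time was used
for increasing set-valued processes by \citet{Aldous}, and the path-cutting
argument goes back to \citet{HR} and \citet{Burago}.

Theorem~\ref{thm:main}(ii) parallels results on critical Bernoulli first-passage
percolation, where passage times are logarithmic in the plane \citep{CCD} and
subpolynomial in higher dimensions \citep{Chayes}. The renormalization in
Section~\ref{ssec:all-d} is inspired by the latter result. Our passage times are
not symmetric, and we have neither lattice symmetries nor positive association.
This is why the shape of the boxes must adapt at every scale.

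\subsection{Notation and conventions}

\begin{itemize}
\item After a linear change of coordinates, the translation lattice is $\Z^d$.
Since $o=0$, we have $\Z^d\subseteq V$. Edges are drawn as straight segments.
\item $|x|$ and $|x|_\infty$ are the $\ell^1$ and $\ell^\infty$ norms, $d_G$ is
the graph distance, $\cB(x,r)$ is the closed ball for $d_G$, and $\Delta$ is the
maximum degree.
\item Constants $c,C>0$ depend only on the graph, the mechanism, and the law,
and may vary between occurrences. By periodicity, $|x-y|\leq Cd_G(x,y)$ and
$d_G(x,y)\leq C(1+|x-y|)$.
\item We fix an integer $r_1\geq1$ such that every vertex is within graph
distance $r_1$ of $\Z^d$, and the endpoints of any two intersecting edges are
within graph distance $r_1$ of one another. We then fix an integer $r_0$ such
that $d_G(x,y)\leq r_1$ implies $|x-y|\leq r_0$.
\end{itemize}

\section{Basic facts}\label{sec:basic}

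\subsection{Balanced functions}

Fix the initial rotors. For $u:V\to\Z_{\geq0}$, let $N_u(x,y)$ count the
occurrences of $x\to y$ among the first $u(x)$ departures from $x$, and set
\[
Iu(y)\coloneqq\sum_{x\sim y}N_u(x,y)\,.
\]
The operator $I$ is monotone, and $I(k\deg)=k\deg$ for every integer $k\geq0$.
Call $u$ \defn{balanced} if it has finite support and $Iu=u$. For finitely
supported $u$ we have $\sum Iu=\sum u$, so either of the inequalities $Iu\geq u$
and $Iu\leq u$ already implies that $u$ is balanced.

\begin{lemma}\label{lem:lattice}
If $u$ and $v$ are balanced, then so are $u\vee v$, $u\wedge v$, $u\wedge\deg$,
and $(u-\deg)_+$.
\end{lemma}

\begin{proof}
Monotonicity gives $I(u\vee v)\geq u\vee v$ and $I(u\wedge v)\leq u\wedge v$,
and the latter also holds with $\deg$ in place of $v$. Since
$N_{(u-\deg)_+}=(N_u-1)_+$, we have $I(u-\deg)_+\geq(u-\deg)_+$.
\end{proof}

\begin{lemma}[Least action]\label{lem:least}
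Start the walk at $x$. If $Iu\leq u$ and $u(x)\geq n\deg(x)$, then $u_t\leq u$
for every finite $t\leq T(n)$. Consequently $T(n)<\infty$ if and only if some
balanced $u$ has $u(x)\geq n\deg(x)$, and then $u_{T(n)}$ is the least such
function.
\end{lemma}

\begin{proof}
Counting arrivals gives $Iu_t=u_t-\mathbf 1_{\{x\}}+\mathbf 1_{\{X_t\}}$.
Suppose that $u_t\leq u$ and $t<T(n)$, and let $y=X_t$. If $y\ne x$, then
$u_t(y)+1=Iu_t(y)\leq Iu(y)\leq u(y)$. If $y=x$, then
$u_t(x)<n\deg(x)\leq u(x)$. In both cases $u_{t+1}\leq u$. The last sentence of
the lemma follows because $\sum u_t=t$, and $u_{T(n)}$ is balanced when
$T(n)<\infty$.
\end{proof}

Taking $u=n\deg$ gives
\begin{equation}\label{eq:few-visits}
u_t\leq n\deg\quad\text{and}\quad t\leq\Delta n|R_t|\qquad
\text{for all finite }t\leq T(n)\,.
\end{equation}

\subsection{The circuit map}

A \defn{cover} of a nonempty finite set $S\subset V$ is a balanced function $u$
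with $u\geq\deg$ on $S$. By Lemma~\ref{lem:lattice}, if $S$ has a cover then it
has a least cover $w_S$, and $w_S\leq\deg$. In that case let $\Phi(S)$ be the
support of $w_S$. Otherwise put $\Phi(S)\coloneqq V$. Also put
$\Phi(V)\coloneqq V$, and abbreviate $\Phi(\{x\})$ to $\Phi(x)$. By
Lemma~\ref{lem:least}, $\Phi(x)$ is the set $A_1$ for the walk started at $x$.
It is therefore connected, and it contains $x$ and the neighbors of $x$.

\begin{proposition}\label{prop:circuit}
Let $S$, $U$, $D$, and $W$ be nonempty finite sets of vertices.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Phi(S)=\bigcup_{x\in S}\Phi(x)$.
\item $\Phi(S)$ does not depend on the rotors in $S$. The event
$\{\Phi(S)\subseteq U\}$ depends only on the rotors in $U$.
\item $A_n=\Phi^n(o)$ for all $n$. If $T(n)<\infty$, then
$u_{T(n)}=\sum_{k<n}w_{A_k}$.
\item If every vertex of $D\setminus W$ has all its neighbors in $D$, then
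$\Phi(D)\subseteq D\cup\Phi(W)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) A cover of $S$ covers each $x\in S$. Conversely, if each $x\in S$ has a
cover, then $\max_{x\in S}w_{\{x\}}$ covers $S$ by Lemma~\ref{lem:lattice}, and
hence equals $w_S$.

(ii) It suffices to consider covers $u$ that equal $\deg$ on $S$. For these,
$N_u=1$ on every edge out of $S$. Whether such a function is balanced thus
depends only on the rotors in its support and outside $S$.

(iii) Write $v_n\coloneqq u_{T(n)}$. The case $n\leq1$ is
Lemma~\ref{lem:least}. Let $n\geq1$ and $T(n)<\infty$, so that $A_n$ is the
support of $v_n$. If $A_n$ has a cover, then $v_n+w_{A_n}$ is balanced, because
$w_{A_n}=\deg$ wherever $v_n>0$. Lemma~\ref{lem:least} then gives
$T(n+1)<\infty$ and $v_{n+1}\leq v_n+w_{A_n}$.

Conversely, suppose that $T(n+1)<\infty$. Lemmas~\ref{lem:lattice}
and~\ref{lem:least} give $(v_{n+1}-\deg)_+\geq v_n$, so $v_{n+1}\geq v_n+\deg$
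on $A_n$. In particular $v_{n+1}$ covers $A_n$, so $v_{n+1}\geq w_{A_n}$.
Together these inequalities give $v_{n+1}\geq v_n+w_{A_n}$ everywhere, which
completes the induction.

(iv) We may assume that $W$ has a cover. Let $u\coloneqq w_W\vee(\mathbf
1_D\deg)$. On $D\setminus W$ we have $Iu=\deg=u$. At every other vertex $u=w_W$,
and $Iu\geq Iw_W=w_W$. Thus $u$ is a cover of $D$.
\end{proof}

By (ii), the event that $S,\Phi(S),\ldots,\Phi^n(S)$ equal given finite sets
depends only on the rotors in the last of them, while the later iterates depend
only on the other rotors. Hence $(\Phi^n(S))_{n\geq0}$ is a Markov chain.

By (iii) and \eqref{eq:few-visits}, the walk is recurrent exactly when
$T(n)<\infty$ for all $n$, that is, when every finite set has a cover. This
event is translation invariant, so it has probability zero or one.

\subsection{The passage time}

For nonempty finite sets $S$ and $Y$, let
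\[
\tau(S,Y)\coloneqq\min\{n\geq0:\Phi^n(S)\cap Y\neq\emptyset\}\,.
\]
By additivity, $\tau(x,y)$ is the distance from $x$ to $y$ in the directed graph
with an arc $x'\to y'$ whenever $y'\in\Phi(x')$, and $\tau(S,Y)$ is the minimum
of $\tau(x,y)$ over $x\in S$ and $y\in Y$. In particular, $\tau$ obeys the
triangle inequality on vertices, and $\tau\leq d_G$. The function
\[
g(z)\coloneqq\E\tau(0,z),\qquad z\in\Z^d\,,
\]
is therefore subadditive and at most $C|z|$.

\begin{lemma}[Restarting]\label{lem:restart}
For deterministic $S$ and $Y$, the variable $\tau=\tau(S,Y)$ satisfies
$\E\tau\leq1/\P\{\tau\leq1\}$. If $\E\tau\leq k$ for an integer $k\geq1$, then
$\P\{\tau>2kj\}\leq2^{-j}$ for all integers $j\geq0$. Hence the maximum of $m$
such variables has mean at most $Ck\log(2m)$.
\end{lemma}

\begin{proof}
On $\{\tau>a\}$, the set $\Phi^a(S)$ is finite and contains $S$. The Markov
property and monotonicity give $\P\{\tau>a+b\}\leq\P\{\tau>a\}\P\{\tau>b\}$.
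Iterate this with step $1$ for the first claim. For the second, iterate with
step $2k$ and use Markov's inequality. The third follows by a union bound.
\end{proof}

\section{Two finite-scale criteria}\label{sec:criteria}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
For the walk started at $x$ we have $|\Phi(x)|\leq T(1)\leq\Delta|\Phi(x)|$. If
$T(1)=\infty$, then the range is infinite by \eqref{eq:few-visits}. So (a)
implies $m\P\{|\Phi(x)|\geq m\}\to0$, which gives (b). Since balls grow
polynomially, (c) implies (a).

Assume (b), and put
\[
\lambda\coloneqq m\max_x\P\{|\Phi(x)|\geq m\}<1,\qquad
q(r)\coloneqq\max_x\P\{\Phi(x)\not\subseteq\cB(x,r)\}\,.
\]
Run the walk from $x$ until it has visited $m$ vertices or completed a circuit,
and let $S\subseteq\cB(x,m)$ be the visited set. If $|S|<m$, then $\Phi(x)=S$.
For a fixed set $U$ of size $m$, the event $\{S=U\}$ depends only on the rotors
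in $U$, so it is independent of $\Phi(U)$. On this event
$\Phi(x)\subseteq\Phi(U)$. By additivity and a union bound,
\[
\P\{\Phi(x)\not\subseteq\cB(x,r+m)\}
\leq\sum_{|U|=m}\P\{S=U\}\,m\,q(r)\leq\lambda q(r)\,.
\]
Thus $q(r+m)\leq\lambda q(r)$, and (c) follows.
\end{proof}

The second criterion concerns blocks of arbitrary shape. For an integer
$d\times d$ matrix $M$ with nonzero determinant, define
\[
\|x\|_M\coloneqq|M^{-1}x|_\infty,\qquad Q_M\coloneqq V\cap M[0,1)^d\,.
\]
Call $M$ \defn{thick} if $|x|\leq r_0$ implies $\|x\|_M\leq1$. In that case
vertices within graph distance $r_1$ of each other are at $M$-distance at most
one.

\begin{lemma}[Escape from blocks]\label{lem:block}
Suppose that $\chi=\infty$. For every integer $K\geq2$ there is $\eta_K>0$ such
that, for every thick $M$,
\[
\P\{\Phi(Q_M)\text{ contains a vertex $x$ with }\|x\|_M>K\}\geq\eta_K\,.
\]
\end{lemma}

\begin{proof}
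Let $\eta_K\coloneqq(2\cdot3^d)^{-(4K+1)^d}$, and suppose that the bound fails
for some thick $M$. Call $z\in\Z^d$ bad if $\Phi(Q_M+Mz)$ contains a vertex at
$M$-distance greater than $K$ from $Mz$. By Proposition~\ref{prop:circuit}(ii),
sites at pairwise $\ell^\infty$ distance greater than $2K$ are bad
independently. Any $n$ distinct sites include at least $n/(4K+1)^d$ that are so
separated. The probability that a given site $z_0$ begins a self-avoiding
$\ell^\infty$-path of $n$ bad sites is thus at most $2^{-n}$.

Let $\mathcal C$ consist of the endpoints of the $\ell^\infty$-paths from $z_0$
whose sites, except possibly the last, are bad. Its radius has an exponential
tail. Let $D$ be the union of the blocks $Q_M+Mz$ over $z\in\mathcal C$, and let
$W$ be the union of those for which $z$ is not bad. Adjacent vertices lie in
equal or $\ell^\infty$-adjacent blocks, so Proposition~\ref{prop:circuit}(iv)
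applies. It shows that $\Phi(Q_M+Mz_0)$ lies within $M$-distance $K$ of
$M\mathcal C$. This gives Proposition~\ref{prop:criterion}(c), contradicting
$\chi=\infty$.
\end{proof}

\section{Finite mean circuit time}\label{sec:finite}

In this section $\chi<\infty$. By Proposition~\ref{prop:criterion}, the radius
of $\Phi(x)$ has an exponential tail, and all iterates of finite sets are almost
surely finite.

\subsection{Concentration}

\begin{lemma}\label{lem:linear}
There is $c>0$ such that $\P\{\tau(x,y)\leq c|x-y|\}\leq e^{-c|x-y|}$ for all
$x,y\in V$.
\end{lemma}

\begin{proof}
For small $\theta>0$, the number
$Z\coloneqq\max_x\E\sum_{y\in\Phi(x)}e^{\theta|y-x|}$ is finite. Additivity and
the Markov property give $\E\sum_{y\in\Phi^n(x)}e^{\theta|y-x|}\leq Z^n$ by
induction. Hence $\P\{\tau(x,y)\leq n\}\leq Z^ne^{-\theta|x-y|}$, and the claim
follows for small $c$.
\end{proof}

We use the inequality of \citet{Freedman} in the following form. If a martingale
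starts at zero, has increments at most $\ell$ in absolute value, and has total
conditional variance at most $v$, then its final value exceeds $\lambda$ in
absolute value with probability at most $2\exp(-\lambda^2/(2v+2\ell\lambda))$.

\begin{lemma}\label{lem:concentration}
For every $p>0$ there is $C_p$ such that, for all integers $L\geq2$ and all
vertices with $d_G(x,y)\leq L$,
\[
\P\{|\tau(x,y)-\E\tau(x,y)|>C_p\sqrt L\log L\}\leq C_pL^{-p}\,.
\]
\end{lemma}

\begin{proof}
Write $\tau\coloneqq\tau(x,y)\leq L$ and $S_j\coloneqq\Phi^j(x)$, and let
$\cF_j$ be generated by $S_0,\ldots,S_j$. For deterministic $S$ put
$H(S)\coloneqq\E\tau(S,y)$, and define
\[
\delta_j\coloneqq H(S_j)-H(S_{j+1})\geq0\,.
\]
The Markov property gives $H(S)=1+\E H(\Phi(S))$ when $y\notin S$. Hence
$\E[\delta_j\mid\cF_j]=\mathbf 1\{j<\tau\}$. Since $H(S_L)=0$, we also have
$\sum_{j<L}\delta_j=\E\tau\leq L$. Therefore
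\begin{equation}\label{eq:martingale}
\E\tau-\tau=\sum_{j<L}\bigl(\delta_j-\E[\delta_j\mid\cF_j]\bigr)\,.
\end{equation}

Let $\ell\coloneqq C_1\log L$, and let $\mathcal A$ be the event that
$\Phi(z)\subseteq\cB(z,\ell)$ for all $z\in\cB(x,L\ell)$. For $C_1$ large in
terms of $p$, we have $\P(\mathcal A^c)\leq L^{-p-1}$. On $\mathcal A$,
additivity places $S_{j+1}$ within distance $\ell$ of $S_j$ for all $j<L$. The
triangle inequality then gives $\delta_j\leq\ell$.

Put $\delta_j'\coloneqq\delta_j\wedge\ell$. Then
\[
\E\sum_{j<L}\E[\delta_j-\delta_j'\mid\cF_j]
=\E\sum_{j<L}(\delta_j-\delta'_j)\leq L\P(\mathcal A^c)\leq L^{-p}\,.
\]
Outside an event of probability $2L^{-p}$, replacing $\delta_j$ by $\delta_j'$
thus changes the right side of \eqref{eq:martingale} by at most one. The new
martingale has increments bounded by $\ell$, and each has conditional variance
at most $\ell\,\E[\delta_j\mid\cF_j]\leq\ell$. Apply Freedman's inequality with
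$v=L\ell$ and $\lambda$ a large multiple of $\sqrt L\log L$.
\end{proof}

\subsection{The mean passage time}

By subadditivity, $\mu(z)\coloneqq\lim_ng(nz)/n$ exists for $z\in\Z^d$ and is at
most $g(z)$. It extends to a Lipschitz, convex, positively homogeneous function
on $\R^d$, and Lemma~\ref{lem:linear} gives $\mu(x)\geq c|x|$. So
$B\coloneqq\{\mu\leq1\}$ is compact and convex, with the origin in its interior.
Periodicity and the bound $\tau\leq d_G$ give
\begin{equation}\label{eq:rounding}
|\E\tau(x,y)-g(z)|\leq C(1+|y-x-z|)\qquad(x,y\in V,\ z\in\Z^d)\,.
\end{equation}

\begin{lemma}\label{lem:mean}
For $z\in\Z^d$ with $|z|\geq2$, we have $g(z)\leq\mu(z)+C\sqrt{|z|}\log|z|$.
\end{lemma}

\begin{proof}
Since
\[
g(z)-\mu(z)=\sum_{j\geq0}2^{-j-1}\bigl(2g(2^jz)-g(2^{j+1}z)\bigr)\,,
\]
it suffices to prove, for large $L\coloneqq|z|$, that
\begin{equation}\label{eq:doubling}
2g(z)\leq g(2z)+C\sqrt L\log L\,.
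\end{equation}
Let $k\coloneqq\tau(0,2z)\leq CL$, and let $U\coloneqq\{y\in V:|y|\leq C_2L\}$
for a large constant $C_2$. Lemma~\ref{lem:linear},
Proposition~\ref{prop:criterion}(c), Lemma~\ref{lem:concentration}, and union
bounds show that the following hold simultaneously with positive probability:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\Phi^k(0)\subseteq U$;
\item $|y-x|\leq C\log L$ whenever $x\in U$ and $y\in\Phi(x)$;
\item $|\tau(x,y)-\E\tau(x,y)|\leq C\sqrt L\log L$ for all $x,y\in U$.
\end{enumerate}
Fix such a configuration. Choose $0=x_0,\ldots,x_k=2z$ with
$x_{i+1}\in\Phi(x_i)$. These vertices lie in $U$, and $\tau(x_i,x_j)=j-i$ for
$i\leq j$. Interpolate them linearly to a curve $\gamma:[0,k]\to\R^d$.

Given a Euclidean unit vector $\xi\in\R^{d+1}$, divide $[0,k]$ into consecutive
intervals of lengths $k\xi_1^2,\ldots,k\xi_{d+1}^2$. Add the increments of
$\gamma$ over these intervals with the signs of the corresponding $\xi_i$. This
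defines a continuous odd map from the $d$-sphere to $\R^d$, which has a zero by
the Borsuk--Ulam theorem. We obtain a partition of $[0,k]$ into two families of
intervals, each family having total increment $z$.

Round the endpoints down to integers. By (2), each increment changes by at most
$C\log L$. By \eqref{eq:rounding} and subadditivity, the sum of
$\E\tau(x_i,x_j)$ over the intervals $[i,j]$ of either family is at least
$g(z)-C\log L$. There are $d+1$ intervals in all, so (3) gives
$k\geq2g(z)-C\sqrt L\log L$. It also gives $k\leq g(2z)+C\sqrt L\log L$, and
\eqref{eq:doubling} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
Almost surely every $T(n)$ is finite, so the walk is recurrent.
Lemmas~\ref{lem:concentration} and~\ref{lem:mean}, together with
\eqref{eq:rounding} and Borel--Cantelli, show that almost surely
\begin{equation}\label{eq:tau-mu}
|\tau(0,x)-\mu(x)|\leq C\sqrt{|x|}\log|x|
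\end{equation}
for all but finitely many $x\in V$. Since $A_n=\{x:\tau(0,x)\leq n\}$ and
$\mu(x)$ is comparable to $|x|$, this proves \eqref{eq:shape-n}.

Let $b$ be the volume of $B$. By convexity, each vertex orbit has
$br^d+O(r^{d-1})$ points in $rB$. Let $\alpha$ be $b$ times the number of
orbits, and let $\beta$ be $b$ times the sum of their degrees. Then
\[
|A_n|=\alpha n^d+O(n^{d-1/2}\log n),\qquad
\sum_{x\in A_n}\deg(x)=\beta n^d+O(n^{d-1/2}\log n)\,.
\]
By Proposition~\ref{prop:circuit}(iii), $T(n+1)-T(n)=\sum_xw_{A_n}(x)$, which
lies between the degree sums over $A_n$ and $A_{n+1}$. Hence
\[
T(n)=(n/\kappa)^{d+1}+O(n^{d+1/2}\log n),\qquad
\kappa\coloneqq\bigl((d+1)/\beta\bigr)^{1/(d+1)}\,.
\]
If $T(n)\leq t<T(n+1)$, then $n=r_t+O(\sqrt{r_t}\log t)$ and
$A_n\subseteq R_t\subseteq A_{n+1}$. This gives \eqref{eq:shape-t} and
\eqref{eq:size}, with $c_*=\alpha\kappa^d$.

Finally, $w_{A_k}(x)$ equals $\deg(x)$ for $k\geq\tau(0,x)$ and vanishes for
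$k<\tau(0,x)-1$. Summing over $k<n$ gives
\[
(n-\tau(0,x))_+\leq\frac{u_{T(n)}(x)}{\deg(x)}\leq(n+1-\tau(0,x))_+\,.
\]
Since $u_{T(n)}\leq u_t\leq u_{T(n+1)}$, estimate \eqref{eq:tau-mu} yields
\eqref{eq:local} for $|x|\leq Cn$. For larger $|x|$, both terms in
\eqref{eq:local} vanish.
\end{proof}

\section{Infinite mean circuit time}\label{sec:infinite}

In this section $\chi=\infty$. We do not assume recurrence. If $n$ is the number
of circuits completed by time $t$, then \eqref{eq:few-visits} gives
\begin{equation}\label{eq:clock}
|A_n|\leq t+1\qquad\text{and}\qquad|R_t|\geq\frac t{\Delta(n+1)}\,.
\end{equation}
Our task is therefore to show that $|A_n|$ grows quickly.

Let $\cV_0$ consist of $r_0$ times the standard basis vectors. For a finite set
$\cV$ with $\cV_0\subseteq\cV\subset\Z^d$, let $\vol(\cV)$ be the largest value
of $|\det M|$ over matrices with columns in $\cV$. A maximizer $M$ is a
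\defn{frame} of $\cV$. By Cramer's rule, replacing a suitable column of $M$ by
$v$ multiplies $|\det M|$ by $\|v\|_M$. Thus every element of $\cV$ has $M$-norm
at most one, and in particular $M$ is thick. Moreover, for $v\in\Z^d$ with
$\|v\|_M\geq1$,
\begin{equation}\label{eq:frame}
\|v\|_M\leq\frac{\vol(\cV\cup\{v\})}{\vol(\cV)}\leq d!\,\|v\|_M\,.
\end{equation}

\subsection{The plane}

Let $d=2$. For a finite set $S\subset V$ containing $\cV_0$, write
$\vol(S)\coloneqq\vol(S\cap\Z^2)$, and put $\vol(V)\coloneqq\infty$.

\begin{lemma}\label{lem:plane}
Let $m\coloneqq2r_1+1$. Every finite connected set $S\supseteq\cV_0\cup\{0\}$
satisfies
\[
\P\{\vol(\Phi^m(S))>2\vol(S)\}\geq\eta_{11}/289\,.
\]
\end{lemma}

\begin{proof}
Let $M$ be a frame of $S\cap\Z^2$. Throughout this proof, use coordinates in
which its columns are $(1,0)$ and $(0,1)$. Integer vectors in these coordinates
belong to the translation lattice. Let $S^+$ be the set of vertices within graph
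distance $r_1$ of $S$, and let $\mathcal A$ be the event that
$\Phi(S^+)\subseteq[-3,3]^2$.

Suppose that $\vol(\Phi^m(S))\leq2\vol(S)$. By \eqref{eq:frame}, the points of
the translation lattice in $\Phi^m(S)$ lie in $[-2,2]^2$. Every vertex of
$\Phi(S^+)\subseteq\Phi^{r_1+1}(S)$ is within graph distance $r_1$ of such a
point, so $\mathcal A$ occurs. It thus suffices to show that
$\P(\mathcal A^c)\geq\eta_{11}/289$. We may assume that
$S^+\subseteq[-3,3]^2$, since otherwise $\mathcal A$ is empty.

Let $\Gamma$ be the union of the edges with both endpoints in $S$. It is a
connected subset of $[-3,3]^2$ containing $(0,0)$, $(1,0)$, and $(0,1)$. The
union of the translates $\Gamma+(i,5)$ with $|i|\leq8$ is therefore connected.
It lies in $\R\times[2,8]$ and contains $(\pm8,5)$, so it crosses the rectangle
$[-8,8]\times[2,8]$ from left to right. In the same way, translates of $\Gamma$
cross the three rotations of this rectangle in the long direction. A curve from
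$[0,1)^2$ to the boundary of $[-8,8]^2$ crosses one of the four rectangles in
the short direction. Hence it meets some $\Gamma+(i,j)$ with $|i|,|j|\leq8$.

Let $W$ be the union of the $289$ translates $S^++(i,j)$ with $|i|,|j|\leq8$. By
the choice of $r_1$, an edge of $G$ that meets one of the corresponding
translates of $\Gamma$ has both endpoints in $W$. Let $D$ consist of the
endpoints of the paths from $Q_M$ whose vertices, except possibly the last, lie
outside $W$. Such paths avoid those translates of $\Gamma$, so
$Q_M\subseteq D\subseteq[-8,8]^2$. Proposition~\ref{prop:circuit}(iv) gives
$\Phi(Q_M)\subseteq D\cup\Phi(W)$. By additivity and translation invariance,
$\Phi(W)\subseteq[-11,11]^2$ outside an event of probability
$289\,\P(\mathcal A^c)$. Lemma~\ref{lem:block} completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:gap-plane}]
The sets $A_n$ are connected and increasing, and they contain $\cV_0$ from a
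deterministic time onward. By Lemma~\ref{lem:plane} and the Markov property, in
each successive block of $m$ circuits $\vol(A_n)$ doubles or is infinite with
conditional probability bounded below. Comparison with independent trials shows
that almost surely $\vol(A_n)\geq e^{cn}$ for all large $n$. Connectedness gives
$\vol(A_n)\leq C|A_n|^2$, so $|A_n|$ also grows exponentially. Now
\eqref{eq:clock} gives $n\leq C\log t$, which proves the first assertion.

If some $T(n)$ is infinite, the second assertion follows from
\eqref{eq:few-visits}. Otherwise $T(n)\geq|A_n|-1\geq e^{cn}$ for large $n$, so
$T(n+1)\geq e^{c/2}T(n)$ infinitely often. For these $n$,
\[
\Delta|R_{T(n+1)}|\geq\sum_xw_{A_n}(x)=T(n+1)-T(n)\geq(1-e^{-c/2})T(n+1)\,.
\qedhere
\]
\end{proof}

\subsection{All dimensions}\label{ssec:all-d}

Since motion may be fast in only some directions, we measure the cost of
reaching a set up to translation. For a nonempty finite set $Y\subset\Z^d$, let
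\[
\cost(Y)\coloneqq\inf_{z\in\Z^d}\max_{y\in Y}g(z+y)\,.
\]
This is monotone and translation invariant, and subadditivity of $g$ gives
\begin{equation}\label{eq:cost}
\cost(Y+Y')\leq\cost(Y)+\cost(Y')\,.
\end{equation}
For a frame $M$, put $P_M\coloneqq\{y\in\Z^d:\|y\|_M\leq2\}$.

\begin{lemma}\label{lem:renormalize}
Let $M$ be a frame of $\cV$, let $k>\cost(P_M)$ be an integer, and let $J\geq1$
be an integer. There is a set $\cV'\supseteq\cV$, with a frame $M'$, such that
\[
2^J\leq\frac{\vol(\cV')}{\vol(\cV)}\leq C^J\qquad\text{and}\qquad
\cost(P_{M'})\leq CJ^2\bigl(k\log(2\vol(\cV))+C^J\bigr)\,.
\]
\end{lemma}

\begin{proof}
Write $Q\coloneqq Q_M$.

\emph{Step 1.} We construct $v_1,\ldots,v_J\in\Z^d$ such that, with $M_j$ a
frame of $\cV\cup\{v_1,\ldots,v_{j-1}\}$,
\begin{equation}\label{eq:jumps}
2\leq\|v_j\|_{M_j}\leq4d+5\qquad\text{and}\qquad\E\tau(Q,Q+v_j)\leq C^J\,.
\end{equation}
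By \eqref{eq:frame}, each new vector multiplies $\vol$ by a factor between $2$
and $d!(4d+5)$. The set $\cV'\coloneqq\cV\cup\{v_1,\ldots,v_J\}$ will therefore
satisfy the first assertion.

Suppose that $v_1,\ldots,v_{j-1}$ have been chosen. Write
$\|\cdot\|\coloneqq\|\cdot\|_{M_j}$ and $K\coloneqq2d+3$. Each $\Phi(x)$ is
connected, and edges have norm at most one. So Lemma~\ref{lem:block} shows that,
with probability at least $\eta_K$, there are $x\in Q_{M_j}$ and $y\in\Phi(x)$
with $K<\|y\|\leq K+1$.

The sets $Q+p$ with $p\in M\Z^d$ partition $V$. The columns of $M$ have norm at
most one, so each point of $p+M[0,1)^d$ is within distance $d$ of $p$. Comparing
volumes, at most $C|\det M_j|/|\det M|\leq C^J$ points $p\in M\Z^d$ have
$\|p\|\leq K+1+d$. By the pigeonhole principle there are deterministic
$p,q\in M\Z^d$ with
\[
\|p\|\leq d+1,\qquad K-d\leq\|q\|\leq K+1+d,\qquad
\P\{\tau(Q+p,Q+q)\leq1\}\geq C^{-J}\,.
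\]
Take $v_j\coloneqq q-p$. Translation invariance and Lemma~\ref{lem:restart} give
\eqref{eq:jumps}.

\emph{Step 2.} We show that
\begin{equation}\label{eq:pair-cost}
\cost(\{0,v_j\})\leq Ck\log(2\vol(\cV))+C^J\,.
\end{equation}
Choose $z\in\Z^d$ with $g(z+y)\leq k$ for all $y\in P_M$. Every $x\in Q$ is
within graph distance $r_1$ of a point of $P_M=-P_M$. Hence $\tau(-z,x)$ and
$\tau(x,z)$ have means at most $k+r_1$. By the triangle inequality,
\[
\tau(-z,z+v_j)\leq\max_{x\in Q}\tau(-z,x)+\tau(Q,Q+v_j)
+\max_{x\in Q}\tau(x+v_j,z+v_j)\,.
\]
Take expectations, using Lemma~\ref{lem:restart}, \eqref{eq:jumps}, and
$|Q|\leq C\vol(\cV)$. This bounds $g(2z+v_j)$ by the right side of
\eqref{eq:pair-cost}. As $g(2z)\leq2k$, we obtain \eqref{eq:pair-cost}.

\emph{Step 3.} Let $y\in P_{M'}$. It is a real linear combination of elements of
$\cV'$ whose coefficients have total absolute value at most $2d$. For
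$j=J,J-1,\ldots,1$ in turn, round the coefficient of $v_j$ toward zero, and
expand the discarded multiple of $v_j$ in the columns of $M_j$. These columns
belong to $\cV\cup\{v_1,\ldots,v_{j-1}\}$. By \eqref{eq:jumps}, each such
operation adds at most $d(4d+5)$ to the total absolute value. We arrive at
\[
y=\sum_{j=1}^Jn_jv_j+y',\qquad n_j\in\Z,\quad|n_j|\leq CJ,\qquad
y'\in\Z^d,\quad\|y'\|_M\leq CJ\,.
\]
The vector $y'$ is a sum of at most $CJ$ elements of $P_M$. Also, for an integer
$a\geq1$, the set $\{nv_j:|n|\leq a\}$ is a translate of the sum of $2a$ copies
of $\{0,v_j\}$. Therefore \eqref{eq:cost} gives
\[
\cost(P_{M'})\leq CJk+CJ\sum_{j=1}^J\cost(\{0,v_j\})\,,
\]
and \eqref{eq:pair-cost} finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:gap}]
Starting from $\cV_0$, apply Lemma~\ref{lem:renormalize} successively with
$J=1,2,\ldots$. After $i$ rounds we have a frame $M^{(i)}$ with
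$2^{i^2/2}\leq|\det M^{(i)}|\leq C^{i^2}$. The integers
$k_i\coloneqq\lfloor\cost(P_{M^{(i)}})\rfloor+1$ satisfy
$k_i\leq Ci^4k_{i-1}+C^i$, and hence $k_i\leq(Ci)^{4i}$.

Since $|P_M|\geq|\det M|$, there is a deterministic set $Y_i\subset\Z^d$ of
$\lceil2^{i^2/2}\rceil$ points on which $g\leq k_i$. Let
$n_i\coloneqq2i^2k_i$. Lemma~\ref{lem:restart} gives
$\P\{Y_i\not\subseteq A_{n_i}\}\leq|Y_i|2^{-i^2}$, which is summable. So almost
surely $|A_{n_i}|\geq2^{i^2/2}$ for all large $i$.

Given a large $t$, let $i$ be least with $2^{i^2/2}>t+1$. By \eqref{eq:clock},
the number of circuits completed by time $t$ is less than
$n_i\leq\exp(C\sqrt{\log t}\log\log t)$, and \eqref{eq:gap} follows.
\end{proof}

\section{The square lattice and graphs of maximum degree three}
\label{sec:examples}

Order the edges out of each vertex $x$ as
$\pi_x(\rho(x)),\pi_x^2(\rho(x)),\ldots,\rho(x)$. A self-avoiding path is
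\defn{live} if at each internal vertex $x_i$ the edge $x_i\to x_{i+1}$ comes
before $x_i\to x_{i-1}$. A directed simple cycle of length at least three is
live if this holds at all its vertices.

Suppose that $u\leq\deg$. Then $N_u$ takes values in $\{0,1\}$, and we call an
edge \defn{used} when $N_u=1$. The used edges out of a vertex form an initial
segment of its order. Let $F(u)$ be the set of used edges whose reverses are not
used. As observed by \citet[Lemma~2.7]{BP}, every path in $F(u)$ is live: at
each internal vertex the forward edge is used and the backward edge is not. The
same holds for cycles.

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
If the walk from $x$ is at $y\neq x$ at a time $t\leq T(1)$, then $u_t\leq\deg$
and $F(u_t)$ is a unit flow from $x$ to $y$. It contains a path from $x$ to $y$,
which is live. By Proposition~\ref{prop:criterion}(c), it suffices to show that
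a live path starting with a given edge reaches distance $r$ with probability at
most $Ce^{-cr}$.

For the clockwise square lattice with uniform rotors, this bound is
\citet[Proposition~5.1]{BP}. For maximum degree three and $d=2$, it is
\citet[Proposition~4.2]{BP}. We repeat the latter argument, which needs only
polynomial growth.

For distinct neighbors $a,a'$ of $b$, let $p(a,b,a')$ be the probability that
$b\to a'$ comes before $b\to a$. Then $p\geq1/3$ and
$\sum_{a'}p(a,b,a')=(\deg(b)-1)/2\leq1$. So $p$ defines a nonbacktracking chain,
which is killed with probability at least $1/2$ at vertices of degree at most
two. By independence, the expected number of live paths of length $n$ with a
given first edge is the probability that this chain survives and is
self-avoiding up to length $n$.

Choose $m$ so that balls of radius $m+1$ have fewer than $2^m$ vertices. From
any directed edge, some nonbacktracking continuation of at most $2m$ steps
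reaches a vertex of degree at most two or repeats a vertex. Indeed, if the first
possibility fails, then two of the $2^m$ continuations of length $m$ end at the
same vertex, and together they contain a cycle. In each block of $2m+1$ steps,
the chain is thus killed or repeats a vertex with conditional probability at
least $3^{-2m}/2$. This gives the exponential bound.
\end{proof}

\section{A harmonic plane graph on which the walk is transient}
\label{sec:harmonic}

\citet[Proposition~1.3]{BP} obtain a transient walk by attaching many leaves to
each vertex of $\Z^2$. A leaf cannot be embedded harmonically, so we replace the
leaves by a fan. The walk no longer reduces to a rotor walk on $\Z^2$, and we
analyze it through live cycles.

Let $m$ be large, and let $e_1,e_2$ be the standard basis. To each vertex $v$ of
the square lattice attach new vertices $v^1,\ldots,v^m$, joined to $v$ by
\defn{spokes}. Add the \defn{rim} path $v^0,v^1,\ldots,v^{m+1}$, where
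$v^0\coloneqq v-e_1$ and $v^{m+1}\coloneqq v+e_2$. Call the resulting graph
$H_m$. Place $v^j$ at
\[
v-b_{m+1-j}\,e_1+b_j\,e_2,\qquad
b_j\coloneqq\frac{\sinh(j\theta)}{\sinh((m+1)\theta)},\qquad\cosh\theta=\frac32\,.
\]
The sequence $b_j+b_{m+1-j}$ is strictly convex with end values $1$. So
$v^1,\ldots,v^m$ lie inside the triangle with corners $v$, $v-e_1$, $v+e_2$.
Since $b_j/b_{m+1-j}$ increases, they appear in clockwise order around $v$, and
the embedding is plane. The identity $3b_j=b_{j-1}+b_{j+1}$ makes it harmonic at
each $v^j$. The edge vectors out of the vertices of one period sum to zero, so
it is harmonic at $v$ as well. Give $H_m$ the clockwise mechanism and uniform
rotors.

The \defn{cell} of $v$ is $\{v,v^1,\ldots,v^m\}$, and we identify it with
$v\in\Z^2$. Eight edges leave it: the lattice edges $\sN,\sE,\sS,\sW$ out of
$v$, and
\[
\sN'=(v^m\to v+e_2),\quad \sE'=(v\to(v+e_1)^1),\quad
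\sS'=(v\to(v-e_2)^m),\quad \sW'=(v^1\to v-e_1)\,.
\]
Each leads to the neighboring cell in the indicated direction. The clockwise
order at $v$ consists of the spokes to $v^1,\ldots,v^m$, followed by
$\sN,\sE',\sE,\sS,\sS',\sW$.

Let $k\coloneqq\lfloor\sqrt m\rfloor$. Call the cell \defn{good} if $\rho(v)$
points to some $v^j$ with $k<j\leq m-k$, and neither $v^0,\ldots,v^{k+1}$ nor
$v^{m-k},\ldots,v^{m+1}$ is live in either direction. Otherwise call it
\defn{bad}. Cells are bad independently, with probability
\[
\delta_m\leq\frac{2k+6}{m+6}+4\Bigl(\frac23\Bigr)^k\longrightarrow0\,.
\]

\begin{lemma}\label{lem:live-cycle}
Suppose that a live cycle contains an edge of type $\sN$ or $\sE$. Then each of
its westward or southward steps between cells has a bad cell at one end.
\end{lemma}

\begin{proof}
Consider a visit of the cycle to a good cell $v$. The cycle cannot traverse
either of the two rim segments in the definition of a good cell. So if it enters
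or leaves along the edge underlying $\sW'$, it follows the rim between that edge
and a spoke to some $v^i$ with $i\leq k$. Such spokes come after $\sW$ in the
order at $v$. Likewise the edge underlying $\sN'$ is joined to a spoke with
$i>m-k$, and such spokes come before $\sN$. Every visit therefore passes through
$v$, so there is at most one visit. Moreover, the exit comes before the reverse
of the entrance in the list
\[
\sN',\ \sN,\ \sE',\ \sE,\ \sS,\ \sS',\ \sW,\ \sW'\,.
\]

Suppose that the cycle steps west from $v$ to $v-e_1$, and that both cells are
good. The exit from $v$ must be $\sW$, and the entrance must be the reverse of
$\sW'$, which comes from $v-e_1$. As neither cell is visited twice, the cycle
has only two steps between cells, of types $\sE'$ and $\sW$.

Suppose instead that it steps south from $v+e_2$ to $v$, and that both cells are
good. The entrance to $v$ must be the reverse of $\sN$, and the exit must be
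$\sN'$. Now the only steps between cells have types $\sS$ and $\sN'$. Both cases
contradict the hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:harmonic}]
Start the walk on $H_m$ at $0$, suppose that $T(1)<\infty$, and let
$u\coloneqq u_{T(1)}\leq\deg$. Since $u$ is balanced, $F(u)$ has equal in- and
out-degrees. Fix a decomposition of it into edge-disjoint directed cycles, all
of which are live.

Let $U$ be the set of $v\in\Z^2$ at which both $\sN$ and $\sE$ are used. It is
finite and contains $0$. If $v\in U$ and $v+e_i\notin U$, then either $v+e_i$ is
bad or $v\to v+e_i$ belongs to $F(u)$. Indeed, a good cell that uses $\sS$ or
$\sW$ also uses $\sN$ and $\sE$.

Let $\Gamma$ be the set of lattice edges directed from the component of $0$ in
$U$ to the infinite component of its complement. Their duals form a circuit
around $0$, so half of them point north or east. Select the cycles of the
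decomposition that contain a northward or eastward edge of $\Gamma$, and let
$\mathcal E$ be the set of their steps between cells. Let $Y$ be the set of
cells that are ends of edges in $\Gamma\cup\mathcal E$. Then $Y$ is
$\ell^\infty$-connected and meets the horizontal axis on both sides of $0$.

Let $b$ be the number of bad cells in $Y$. Half the steps in $\mathcal E$ go
west or south, and a cell meets eight edges to other cells. So
Lemma~\ref{lem:live-cycle} gives $|\mathcal E|\leq16b$. Each northward or
eastward edge of $\Gamma$ has a bad head or lies in $\mathcal E$, so
$|\Gamma|\leq2(2b+16b)$. Hence $|Y|\leq2(|\Gamma|+|\mathcal E|)\leq104b$.

There are at most $C^n$ possible sets $Y$ of size $n$, with $C$ absolute.
Therefore
\[
\P\{T(1)<\infty\}\leq\sum_{n\geq1}\bigl(2C\delta_m^{1/104}\bigr)^n<1
\]
for large $m$. By the zero--one law of Section~\ref{sec:basic}, the walk is
almost surely transient. Some $T(n)$ is then infinite, and \eqref{eq:few-visits}
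gives $\liminf|R_t|/t>0$.
\end{proof}

\section{Open questions}\label{sec:open}

Theorem~\ref{thm:main} reduces the range exponent of any given model to the
finiteness of $\chi$. We have not decided this in several natural cases.

\begin{problem}[Particular lattices]
For uniform rotors, is $\chi$ finite on the clockwise triangular lattice? The
simulations reported by \citet{BP} suggest so, and
Proposition~\ref{prop:criterion}(b) would then provide a finite certificate. Is
$\chi$ infinite on $\Z^d$ for $d\geq3$?
\end{problem}

\begin{problem}[Symmetric plane graphs]
The graph $H_m$ has a preferred direction. Is the clockwise walk with uniform
rotors recurrent on every doubly periodic plane graph that is invariant under a
nontrivial rotation?
\end{problem}

\begin{problem}[Sharp rates]
When $\chi=\infty$, is $|R_t|/t$ bounded away from zero in probability? When
$\chi<\infty$, can the exponent $1/2$ in \eqref{eq:shape-n} be lowered? On the
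square lattice, the data of \citet{KD} are consistent with the
Kardar--Parisi--Zhang value $1/3$.
\end{problem}

\end{document}
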